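\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\FP}{\mathbf{P}}
\newcommand{\FI}{\mathbf{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\epsilon}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
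\newcommand{\bl}{\bar\ell}
\newcommand{\ls}{\lesssim}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\aav}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dv}{Div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}
\title[Viscous heating for renormalized solutions]{Viscous heating for renormalized solutions of the Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The incompressible Navier-Stokes-Fourier system with viscous heating describes a gas whose velocity has the size of the Knudsen number $\eps$ and whose temperature fluctuation has size $\eps^2$. We derive this system from DiPerna-Lions solutions of the hard sphere Boltzmann equation. For planar flows the limit is global in time and holds for every initial velocity of finite energy, with no smallness or regularity. In the three-dimensional periodic box it holds as long as the Navier-Stokes flow is smooth, and we also obtain the optimal rate $O(\eps^4)$ for the relative entropy. The planar result rests on a kinetic form of Ladyzhenskaya's inequality. To prove it, we bound the conservation defects by the determinant of a positive tensor and apply compensated integrability.
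\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{The problem}
Friction turns the kinetic energy of a gas into heat. We ask whether the law of this conversion in an incompressible flow follows from the Boltzmann equation under the physical bounds alone, that is, for the global weak solutions of DiPerna and Lions. We consider hard spheres in the diffusive scaling,
\begin{equation}\label{BE}
\eps\pa_tF+v\cdot\na_xF=\frac1\eps Q(F,F),\qquad F|_{t=0}=F_0,\qquad x\in\Omega,\ v\in\R^3,
\end{equation}
where $\Omega=\R^2$ or $\Omega=\T^3$. When $\Omega=\R^2$, vector fields still have three components and $\pa_{x_3}=0$. The collision operator is
\[
Q(F,H)=\frac14\int_{\R^3\times\Sp^2}(F'H'_*-FH_*)|v-v_*|\,dv_*d\om,\qquad
v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\om .
\]

The natural entropy bound controls fluctuations of size $\eps$. The heat released by friction has size $\eps^2$, which is also the size of the mass and energy that this bound allows to stay arbitrarily far from equilibrium. In addition, weak solutions are not known to satisfy a local balance of energy or of entropy.

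\subsection{Odd-even expansion and renormalized solutions}
Let $M=(2\pi)^{-3/2}e^{-|v|^2/2}$, $M_U=M(v-U)$ and $\av f=\int fM\,dv$. Set
\[
\Gamma(f,g)=M^{-1}Q(Mf,Mg),\qquad Lf=-\Gamma(1,f)-\Gamma(f,1),
\]
and let $\FP$ be the orthogonal projection of $L^2(Mdv)$ onto $\ker L=\mathrm{span}\{1,v,|v|^2\}$. Put
\[
\psi=\tfrac12(|v|^2-5),\qquad A=v\otimes v-\tfrac13|v|^2I,\qquad B=v\psi,
\]
and let $\hat A=L^{-1}A$ and $\hat B=L^{-1}B$ be orthogonal to $\ker L$. The viscosity and the heat conductivity are $\mu=\frac1{10}\av{A:\hat A}$ and $\ka=\frac13\av{B\cdot\hat B}$.

Bardos, Levermore, Ukai and Yang \cite{BLUY} considered solutions $F=M(1+\eps f_1+\eps^2f_2+\cdots)$ with $f_1$ odd and $f_2$ even in $v$. They found
\begin{equation}\label{f12}
f_1=u\cdot v,\qquad f_2=\rho+\theta\frac{|v|^2-3}2+\frac{(u\cdot v)^2-|u|^2}2-\hat A:\na u,
\end{equation}
where
\begin{equation}\label{INSF}
\left\{\begin{aligned}
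&\pa_tu+u\cdot\na u+\na p=\mu\Delta u,\qquad \dv u=0,\qquad p=\rho+\theta,\\
&(\pa_t+u\cdot\na)\big(\tfrac32\theta-\rho\big)=\ka\Delta\theta+\CV,\qquad \CV=\tfrac\mu2|\na u+(\na u)^T|^2 .
\end{aligned}\right.
\end{equation}
The term $\CV$ is the viscous heating. With $s=\frac32\theta-\rho$ and $\ka_1=\frac25\ka$, the last equation reads
\begin{equation}\label{heat}
\pa_ts+\dv(us)-\ka_1\Delta s=\ka_1\Delta p+\CV,
\end{equation}
and $(\rho,\theta)$ is recovered from $(s,p)$.

Let $h(y)=y\log y-y+1$ and $d\Sigma=\frac14|v-v_*|\,dv\,dv_*d\om$. The relative entropy and the entropy dissipation are
\[
H(F|M_U)=\iint M_U\,h(F/M_U)\,dv\,dx,\qquad D=\frac14\int(F'F_*'-FF_*)\log\frac{F'F'_*}{FF_*}\,d\Sigma .
\]
By a \emph{renormalized solution} of \eqref{BE} we mean a nonnegative $F\in C([0,\infty);L^1_{loc})$ with $F(0)=F_0$ and the following properties. First,
\begin{equation}\label{ren}
(\eps^2\pa_t+\eps v\cdot\na_x)\beta(F/M)=M^{-1}\beta'(F/M)\,Q(F,F)
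\end{equation}
for all $\beta\in C^1([0,\infty))$ that are constant near infinity. Second, there is a positive semidefinite matrix $\fm(t)$ of measures on $\Omega$ such that
\begin{equation}\label{cons}
\eps\pa_t\!\int\! F\,dv+\dv\!\int\! vF\,dv=0,\qquad \eps\pa_t\!\int\! vF\,dv+\dv\Big(\int\! v\otimes vF\,dv+\fm\Big)=0,
\end{equation}
and, for almost every $t>0$,
\begin{equation}\label{ent}
H(F(t)|M)+\frac12\int_\Omega\tr\fm(t)+\frac1{\eps^2}\int_0^t\!\!\int_\Omega D\le H(F_0|M).
\end{equation}
Such solutions exist whenever $H(F_0|M)<\infty$; see \cite{DL,Li,LiM} and \cite[Chapter 2]{SR09}. The construction is the same for data that do not depend on $x_3$. By the chain rule for the transport operator, $\beta$ in \eqref{ren} may also depend smoothly on $(t,x,v)$.

\subsection{Main results}
For a family of data $F_0^\eps$ we define
\[
e_0^\eps=\eps^{-2}\int\psi\,(F_0^\eps-M)\,dv .
\]
Formally, this is the initial value of $s+\frac12|u|^2$.

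\begin{theorem}\label{T1}
Let $\Omega=\R^2$ and let $u_0\in L^2(\R^2;\R^3)$ be divergence free. Assume that, as $\eps\to0$,
\begin{description}
\item[$(\CA_1)$] $\eps^{-1}\int vF_0^\eps\,dv\to u_0$ in $\mathcal D'$, and $\limsup\eps^{-2}H(F_0^\eps|M)\le\frac12\|u_0\|_2^2$;
\item[$(\CA_2)$] $e_0^\eps$ is bounded in $L^1+L^2$ and converges in $\mathcal D'$ to some $e_0$.
\end{description}
Then \eqref{INSF} has a unique global solution with $u(0)=u_0$ and $s(0)=s_0:=e_0-\frac12|u_0|^2$ such that, on each strip $(0,T)\times\R^2$,
\[
u\in L^\infty_tL^2_x\cap L^2_tH^1_x,\qquad p\in L^2,\qquad s\in L^{3/2}+L^2 .
\]
Let $F^\eps$ be any renormalized solutions with data $F_0^\eps$. For every measurable $\phi(v)$ with $|\phi|\le C(1+|v|^2)$ we have, in the sense of distributions in $(t,x)$,
\begin{equation}\label{conv}
\frac1\eps\int\phi\,(F^\eps-M)\,dv\to\av{\phi f_1},\qquad
\frac1{\eps^2}\int\phi\,(F^\eps-M)\,dv\to\av{\phi f_2}\quad\text{if $\phi$ is even}.
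\end{equation}
\end{theorem}

Condition $(\CA_1)$ is the entropic convergence of \cite{BGL}. For any divergence free $u_0\in L^2$ and any $0\le\theta_0\in L^1$, the Maxwellians with density $1$, velocity $\eps u_0$ and temperature $1+\eps^2\theta_0$ satisfy both hypotheses. The hypotheses also allow sound waves of amplitude much larger than $\eps^2$, which is why the convergence of the even part is stated in the weak sense.

\begin{theorem}\label{T2}
Let $\Omega=\T^3$ and let $u$ be a smooth solution of the Navier-Stokes equations in \eqref{INSF} on $[0,T]$, with $u(0)=u_0$. There are $C,\eps_0>0$, depending only on $u$ and $T$, such that for $\eps\le\eps_0$ every renormalized solution satisfies
\begin{equation}\label{rate}
\esssup_{0\le t\le T}H(F(t)|M_{\eps u(t)})\le C\big\{H(F_0|M_{\eps u_0})+\eps^4\big\}.
\end{equation}
Suppose moreover that
\[
H(F_0^\eps|M_{\eps u_0})=o(\eps^3),\qquad\iint(F_0^\eps-M)\,dv\,dx=0,\qquad e_0^\eps\to e_0\ \text{in }\mathcal D'(\T^3).
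\]
Then \eqref{conv} holds on $(0,T)\times\T^3$. Here $s$ solves \eqref{heat} with $s(0)=e_0-\frac12|u_0|^2$, and the mean of $p$ is fixed by $\int\rho\,dx=0$.
\end{theorem}

Unless $u$ is constant, the power $\eps^4$ in \eqref{rate} is optimal. This follows from \eqref{conv} and the Csisz\'ar-Kullback inequality, because $f_2$ contains the term $\hat A:\na u$. We do not treat three-dimensional Leray solutions beyond a possible singularity. The proof of Theorem \ref{T1} uses dispersion and does not cover finite energy data on $\T^2$.

There are two main lines of work on the incompressible limit. The first concerns regular solutions near a Maxwellian \cite{DEL,BU,Guo,Bri,GT}, where rates and higher order expansions are available. System \eqref{INSF} was derived, and justified in a perturbative setting, in \cite{BLUY}. Its steady version is discussed formally in \cite{AGK}. The work closest to ours is that of Guo and Liu \cite{GL}. They justified \eqref{INSF} on $\T^3$, with exponential decay in time, for small and smooth fluid data and for bounded kinetic data prepared by a six-term expansion.

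The second line is the program of Bardos, Golse and Levermore \cite{BGL} for renormalized solutions. After the work of Lions and Masmoudi \cite{LiM}, the Navier-Stokes-Fourier limit was proved by Golse and Saint-Raymond \cite{GS04,GS09} and extended in \cite{LeM}. These theorems identify the term of order $\eps$ by compactness. They give no rate, and in our regime the limiting temperature they produce is zero. The relative entropy method was applied to kinetic equations in \cite{GLS} under additional hypotheses on the solutions, and without such hypotheses to the incompressible Euler limit in \cite{SR03}. To our knowledge, neither viscous heating nor the rate \eqref{rate} has been obtained for renormalized solutions before. Nonuniqueness of renormalized solutions has recently been announced in \cite{OAI}; our results apply to all of them.

The main points of the proof are the following.
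\begin{itemize}
\item We obtain the temperature from a renormalized balance of \emph{entropy}. The energy flux contains the work of the acoustic pressure, which is too large to be controlled. In the entropy flux this term cancels.
\item The Navier-Stokes limit needs conservation defects of size $o(\eps^3)$ in \eqref{ren}, whereas we need $o(\eps^4)$. The difficulty comes from the part of $F$ that is much larger than $M$. We show that this part can interact with the rest of the gas only if entropy is produced or its own stress tensor is nondegenerate. The determinant of that tensor is controlled by Serre's compensated integrability \cite{Se}. Serre applied his inequality to the tensor of the whole gas, in the case of finite mass.
\item Together with velocity averaging \cite{GLPS} on dyadic level sets, this gives an $L^4_{t,x}$ estimate for every planar renormalized solution. It plays the role of Ladyzhenskaya's inequality.
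\item In three dimensions we modulate the dissipation along with the entropy, in the spirit of \cite{GLS}.
\end{itemize}

Section \ref{pre} contains the estimates on collisions. In Section \ref{bal} we derive the entropy balance and identify its limit. Sections \ref{L4} and \ref{mod} give the a priori estimates in the plane and in the periodic box. The theorems are proved in Section \ref{pf}.

\subsection{Notations and norms}
We write $X\ls Y$ or $X=O(Y)$ if $|X|\le CY$ with $C$ independent of $\eps$, and we usually drop the superscript $\eps$. We set $\nu=(1+|v|^2)^{1/2}$, $|f|_2^2=\av{f^2}$ and $|f|_\nu^2=\av{\nu f^2}$. Further,
\[
[\phi]=\phi'+\phi_*'-\phi-\phi_*,\qquad\aav f=\frac14\int fMM_*\,d\Sigma,
\]
so that $\av{\phi L\phi}=\aav{[\phi]^2}\gtrsim|(\FI-\FP)\phi|_\nu^2$. For $y\in\R^3$ we put $y_h=(y_1,y_2)$.

\section{Preliminary}\label{pre}
Fix a smooth odd function $\chi$ with $0\le\chi'\le1$, $\chi(y)=y$ for $|y|\le1$, and $\chi'(y)=0$ for $|y|\ge2$. Given a density $F(v)$, set $G=F/M$, $g=\sqrt G-1$ and
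\[
\ell=\chi(\log G),\qquad\bl=\FP\ell=a+b\cdot v+c\,\tfrac12(|v|^2-3),\qquad z=\ell-\bl .
\]
We also use a second truncation at a much higher level:
\[
\Phi=8M^{9/10},\qquad F^<=\Phi\,\chi(F/\Phi),\qquad F^>=F-F^< .
\]
A velocity is called \emph{good} if $|\log G|\le1$, \emph{bad} otherwise, and \emph{heavy} if $F>\Phi$. Heavy velocities have $\log G>2$. The function $F^>\ge0$ is supported on them, and $F\le2\Phi+F^>$. A collision is called bad, or heavy, if one of its four velocities is. Let $D_b$ be the part of $D$ that comes from bad collisions, and define
\begin{gather*}
n=\min(1,|g|_2),\qquad\zeta=\min(1,\sqrt D+n^2),\qquad\fh=\av{h(G)},\\
\tau=\int_{\rm bad}\nu(F+M)\,dv,\qquad\fe=\int_{\rm heavy}\nu^2F\,dv,\\
\bA=\int(1,v_h)\otimes(1,v_h)\,F^>dv,\qquad\Lambda=(\det\bA)^{1/2}.
\end{gather*}
The following inequalities are elementary:
\begin{equation}\label{el}
|g|_2^2\le\fh,\qquad\fe\ls\fh-\av{h(e^\ell)},\qquad|\ell|\ls\min(1,|g|),\qquad|\ell-2g|\ls\min(g^2,|g|).
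\end{equation}
By H\"older's inequality, for any fixed $k$ and $m$,
\begin{equation}\label{hol}
\int\nu^m|f|\,dv\ls\Big(\int|f|\,dv\Big)^{7/8}\qquad\text{whenever }|f|\ls\nu^k\Phi .
\end{equation}

The first lemma is a variant of the relaxation estimate in \cite[Section 3]{GS09}.

\begin{lemma}\label{relax}
There is $\de_0\in(0,1)$ such that $n\le\de_0$ implies
\[
|(\FI-\FP)g|_\nu+|\ell-2\FP g|_2+\sqrt\tau\ls\sqrt D+n^2 .
\]
In all cases $|z|_2\ls\zeta$, $\min(1,\tau)\ls\zeta^2$ and $\tau\ls D+n^4+\fh\one_{n>\de_0}$.
\end{lemma}
\begin{proof}
Let $q=2(\sqrt{G'G'_*}-\sqrt{GG_*})$, so that $\aav{q^2}\le D$. Since $Lg=\Gamma(g,g)-\Gamma(\sqrt G,\sqrt G)$, the Cauchy-Schwarz inequality gives
\begin{equation}\label{Lg}
\av{\phi Lg}=\tfrac12\aav{q[\phi]}+O(|\phi|_\nu|g|_\nu|g|_2).
\end{equation}
Take $\phi=g^\perp:=(\FI-\FP)g$ and use $|g|_\nu\ls|g|_2+|g^\perp|_\nu$. For small $\de_0$ this yields $|g^\perp|_\nu\ls\sqrt D+n^2$. Next, $\min(g^2,|g|)\ls(\FP g)^2+|g^\perp|$, and $F+M\ls M\min(g^4,g^2)$ at bad velocities. This proves the first assertion. If $n>\de_0$, then $\zeta\gtrsim1$ and $\tau\ls1+\fe\ls\fh$, which gives the rest.
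\end{proof}

We now estimate collisions with heavy particles. Let $W=e^{|v|^2/100}$, $V=v-v_*$ and $\om_0=V/|V|$. The set
\[
S_1=\{\om\in\Sp^2:\ |(\om_0\times\om)_3|\ge\tfrac12|(\om_0)_h|\}
\]
has half the measure of the sphere, for almost every $V$.

\begin{lemma}\label{det}
The quantity
\[
K_1=\int_{v_*\ {\rm heavy},\ \om\in S_1}W\min(\Phi F_*,F'F_*')\,d\Sigma
\]
satisfies $K_1\ls\tau$ and $K_1\ls\int_{\rm heavy}\nu\Phi\,dv+\Lambda^{2/3}+\Lambda$.
\end{lemma}
\begin{proof}
The first bound follows by keeping $\Phi F_*$ in the minimum. For the second, put $f=\sqrt{F^>}$. As $F\le2\Phi+f^2$ and $\Phi'\Phi_*'=\Phi\Phi_*$,
\begin{equation}\label{four}
\min(\Phi F_*,F'F_*')\ls\Phi\Phi_*+\sqrt{\Phi\Phi'}f_*f_*'+\sqrt{\Phi\Phi_*'}f_*f'+\sqrt\Phi f_*f'f_*' .
\end{equation}
The first term contributes $O(\int_{\rm heavy}\nu\Phi)$. We may assume $f\not\equiv0$, and then $\bA$ is invertible. The function $N(v)=(1,v_h)\cdot\bA^{-1}(1,v_h)$ satisfies
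\begin{equation}\label{N}
\int Nf^2dv=3,\qquad\int_{\R^2}N^{-3/2}dv_h=\frac12\int_{\Sp^2}(\om\cdot\bA^{-1}\om)^{-3/2}d\om=2\pi\Lambda .
\end{equation}

Consider the second term of \eqref{four}, integrated over all $\om$. In the Carleman variables $y=v'-v_*$ and $y_*=v_*'-v_*$ we have $d\Sigma=\de(y\cdot y_*)\,dy\,dy_*dv_*$ and $v=v'+y_*$. Since $W\sqrt{\Phi\Phi'}\ls e^{-(|v|^2+|v'|^2)/5}$, integration in $y$ leaves at most
\[
C\iint|y_*|^{-1}e^{-|y_*|^2/20}f(v_*)f(v_*+y_*)\,dy_*dv_*\ls\sum_{j\in\mathbb Z}\|f\|^2_{L^{6/5}(j\le v_3<j+1)},
\]
by the Hardy-Littlewood-Sobolev inequality. On each slab write $f=(\sqrt Nf)N^{-1/2}$ and apply H\"older's inequality with exponents $2$ and $3$. By \eqref{N} the sum is $O(\Lambda^{2/3})$. The third term is the same after the change $\om\mapsto-\om$.

For the last term, let $d_0$ be the determinant of the three vectors $(1,w_h)$, $w\in\{v_*,v',v_*'\}$. On $S_1$,
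\[
|d_0|=|(y\times y_*)_3|=\tfrac12|V|^2|(\om_0\times\om)_3|\ge\tfrac14|V||V_h| .
\]
Hadamard's inequality for the vectors $\bA^{-1/2}(1,w_h)$ gives $|d_0|\le\Lambda(N_*N'N_*')^{1/2}$. With $k=\sqrt Nf$, the last term therefore contributes at most
\[
\Lambda\int\frac{W\sqrt\Phi}{|V_h|}k_*k'k_*'\le\Lambda\Big(\int\frac{(k'k_*')^2}{|(\om_0)_h|}\Big)^{1/2}\Big(\int\frac{W^2\Phi\,k_*^2}{|V||V_h|}\Big)^{1/2},
\]
where the integrals are taken with respect to $dv\,dv_*d\om$. The first factor is bounded, because $dv\,dv_*d\om=dv'dv_*'d\om_0$ and $|(\om_0)_h|^{-1}\in L^1(\Sp^2)$. The second is bounded because $(|V||V_h|)^{-1}$ is uniformly locally integrable on $\R^3$.
\end{proof}

All errors caused by renormalization will be measured by
\[
\CM=D_b+\int_{F(v)\le2\Phi(v)}\big(\one_{\text{bad collision}}+\nu(v)^2\one_{\text{heavy collision}}\big)|F'F_*'-FF_*|\,d\Sigma .
\]
For example, if $\phi\in\ker L$, then
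\begin{equation}\label{def}
\Big|\int\phi\,\chi'(F/\Phi)\,Q(F,F)\,dv\Big|\ls\CM .
\end{equation}
Indeed, on the symmetric set of collisions that are not heavy, $\chi'=1$, the integrand is $O(\nu^2\Phi\Phi_*)$, and its integral vanishes.

\begin{lemma}\label{defect}
We have $\CM\ls D_b+\sqrt{D_bK}$, where $K=\min(\tau,\zeta^2+\Lambda)$.
\end{lemma}
\begin{proof}
By the two preceding lemmas, $\min(1,\tau)\ls K$ and $K_1\ls\min(\tau,1+\Lambda)\ls K$. Put $X=F'F'_*$, $Y=FF_*$ and $d(X,Y)=(X-Y)\log(X/Y)$.

On a bad collision that is not heavy, use $|X-Y|\ls d+\sqrt{d\min(X,Y)}$. If $w$ is a bad velocity and $w_*$ is its partner, then $\min(X,Y)\le\min(F,\Phi)(w)\Phi(w_*)$. The integral of this is $O(\min(1,\tau))$, so the Cauchy-Schwarz inequality gives the required bound.

For heavy collisions we introduce a third pair of velocities, chosen in a nondegenerate position. Let $S_2=\{\om:|\om\cdot(v+v_*)|\le\frac12|v+v_*|\}$, which also has half the measure of the sphere. Let $\tilde\om$ range over $S_1$ if $v_*$ is heavy, and over $S_2$ otherwise. Let $\tilde v,\tilde v_*$ be the corresponding outgoing velocities and put $Z=F(\tilde v)F(\tilde v_*)$. We average the following bounds over $\tilde\om$. In the variables $(v+v_*,|V|,\om_0,\om,\tilde\om)$, the measure $d\Sigma\,d\tilde\om$ is symmetric in the three directions.

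Let $X_+$ and $X_-$ be the largest and the smallest of $X,Y,Z$, and let $\la=5+|v|^2/200$. If $X_+>e^\la X_-$, then the collision joining these two pairs is bad, and $\nu^2|X-Y|\ls d(X_+,X_-)$. This case contributes $O(D_b)$. Otherwise
\[
\nu^2|X-Y|\le\nu^2\sqrt{d(X,Y)X_+}\ls\sqrt{d(X,Y)}\sqrt{W\min(Y,Z)} .
\]
It remains to show that the integral of $W\min(Y,Z)$ over heavy collisions with $F(v)\le2\Phi(v)$ is $O(K)$.

The part where $v_*$ is heavy is $O(K_1)$. In the other part, put $E=|v|^2+|v_*|^2$. Then $W\le e^{E/100}$ and $Y\ls e^{-9E/20}$, so this part is $O(1)$. We claim that it is also $O(\tau)$. Suppose first that $\tilde v$ and $\tilde v_*$ are good, so that $Z\ls e^{-E/2}$. One of $v,v',v_*'$, say $w$, is heavy and thus has $F(w)\gtrsim e^{-9E/20}$. Hence $WZ\ls F(w)e^{-E/25}$. Suppose next that one of $\tilde v,\tilde v_*$, say $w$, is bad. Since $\tilde\om\in S_2$, we have $|w|^2\le\frac34E$, and hence $WY\ls M(w)e^{-E/25}$. In both cases the integral is $O(\tau)$ by the symmetry of the measure.
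\end{proof}

The next lemma says that $n$ is visible on a substantial set of velocities, unless $D$ or $\Lambda$ is large. Let $d\varpi=\nu^{-1}M\,dv$.

\begin{lemma}\label{alt}
There is $c_0>0$ such that either $D+\Lambda\ge c_0n^4$ or $\varpi\{|\ell|>c_0n\}\ge c_0$.
\end{lemma}
\begin{proof}
Suppose that $0<n\le\de_1$, with $\de_1$ small, and that $D\le n^4$. Then $|\FP g|_2\ge n/2$ and $|\ell-2\FP g|_2\ls n^2$ by Lemma \ref{relax}. As $\ker L$ is finite dimensional, the second alternative follows from Chebyshev's inequality.

Now let $n>\de_1$, and fix $\de_2\ll\de_1^2$. If $|\ell|_2\ge\de_2$, the second alternative holds because $|\ell|\le2$. If $|\ell|_2<\de_2$, the bad set has $M$-measure at most $\de_2^2$. Therefore $\int_{\rm bad}\nu\Phi\ls\de_2$ and
\[
\de_1^2\le|g|_2^2\ls\de_2+\int_{\rm heavy}F\,dv .
\]
Good velocities fill at least half of the unit ball, so $\int_{\rm good}|v-v_*|F\,dv\gtrsim1$ for all $v_*$. Integrate the inequality $Y\ls d(X,Y)+\min(X,Y)$ over $v$ good, $v_*$ heavy and $\om\in S_1$. By Lemma \ref{det},
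\[
\int_{\rm heavy}F\,dv\ls D+K_1\ls D+\de_2+\Lambda^{2/3}+\Lambda .
\]
Thus $D+\Lambda\gtrsim1$.
\end{proof}

We need the following form of the entropic convergence results of \cite{BGL}.

\begin{lemma}\label{entc}
Let $F^\eps(x,v)$ satisfy $H(F^\eps|M)\ls\eps^2$. If $|\phi|\ls\nu^2$, then $\int\phi(F-M)dv-\av{\phi\ell}=o(\eps)$ in $L^1_{loc}$. If $b/\eps\to w$ in $\mathcal D'$, then $\liminf\eps^{-2}H(F|M)\ge\frac12\|w\|_2^2$. If in addition $\limsup\eps^{-2}H(F|M)\le\frac12\|w\|_2^2$, then
\[
\ell/\eps\to w\cdot v\ \text{ in }L^2(Mdvdx),\qquad\eps^{-2}\av{h(e^\ell)}\to\tfrac12|w|^2\ \text{ and }\ \eps^{-2}\fe\to0\ \text{ in }L^1 .
\]
\end{lemma}
\begin{proof}
Since $|G-1-\ell|\ls h(G)$, the first difference is $O(\fh^{7/8}+\fh)$ by \eqref{el} and \eqref{hol}. Write $h(e^\ell)=\frac12k^2$, where $k=\ell+O(\ell^2)$ and $|k|\sim|\ell|$. The families $k/\eps$ and $\ell/\eps$ are bounded in $L^2$ and have the same weak limits. Each such limit has the projection $w\cdot v$ onto the span of $v$. This gives the lower bound. Under the last hypothesis the norms converge, so $k/\eps\to w\cdot v$ strongly and $\int(\fh-\av{h(e^\ell)})dx=o(\eps^2)$. Finally, $\ell/k$ is bounded and tends to $1$ in measure.
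\end{proof}

We close with two known facts. The functions $\hat A$ and $\hat B$ are rotation covariant and have at most polynomial growth \cite{GS05}. The gradient $\na_v\hat A$ also has polynomial growth. To see this, differentiate $L\hat A=A$, using that the gain part of $L$ has the kernel $C|v-v'|^{-1}\exp\{-(v'\cdot(v'-v))^2/2|v'-v|^2\}$.

Next, for $f=u\cdot v$ and any linear combination $z_0$ of the entries of $\hat A$,
\[
\av{\hat B(\Gamma(f,z_0)+\Gamma(z_0,f))}+\av{\hat BfLz_0}=\av{vfz_0}.
\]
This identity is due to \cite[Section 2]{BLUY} and is restated in \cite[Lemma 2.2]{GL}. Define
\[
T_\phi(f,z)=\int\phi\,(f+f_*)[z]MM_*\,d\Sigma .
\]
Since $f'z_*'+z'f_*'-fz_*-zf_*=(f+f_*)[z]-[fz]$ for $f\in\ker L$, the identity is equivalent to
\begin{equation}\label{gal}
T_{\hat B}(f,z_0)+\av{(B-v)fz_0}=-\av{\hat BfLz_0}.
\end{equation}
By symmetry, $T_\phi(f,z)=0$ when $\phi,f\in\ker L$.

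\section{Entropy balance and the heat equation}\label{bal}
\subsection{Renormalized balance laws}
Let $F$ be a renormalized solution. We shall use that $|\bl|\ls n\nu^2$, $|z|\ls\nu^2$ and $n^2\le\zeta$. With Lemma \ref{relax} and \eqref{hol}, these give
\begin{equation}\label{rem}
\av{\nu^m(z^2+\ell^2|z|+\ell^4)}+\int\nu^m|F^<-Me^\ell|\,dv\ls\zeta^{7/4}\qquad\text{for each }m .
\end{equation}
For $\phi$ of polynomial growth, let $Z_\phi=\av{\phi\one_{|v|\le R}(e^\ell-1)}$, where $R=|\log\eps|$. Then
\begin{equation}\label{Z}
Z_\phi=\av{\phi(\bl+z+\tfrac12\bl^2)}+O(\zeta^{3/2}+\eps^2n).
\end{equation}

\begin{lemma}\label{mom}
With $\mathcal R=\zeta^{7/4}+\eps^2\zeta+\eps^{-1/4}\CM$, we have
\begin{equation}\label{momeq}
\eps^2\pa_tZ_\phi+\eps\dv Z_{v\phi}=-\av{zL\phi}+T_\phi(\bl,z)+O(\mathcal R).
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{ren}, the left side equals
\[
\int\phi\one_{|v|\le R}\,G^{-1}e^\ell\chi'(\log G)(F'F_*'-FF_*)\,d\Sigma .
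\]
On collisions that are not bad, the integrand coincides with that of
\[
\int\phi\one_{|v|\le R}\,(e^{\ell'+\ell_*'}-e^{\ell+\ell_*})MM_*\,d\Sigma .
\]
Bad collisions contribute $O(R^m\CM)$ to the first integral, for some $m$. By H\"older's inequality they contribute $O(\min(1,\tau)^{7/8})$ to the second. As $[\ell]=[z]$ and $\ell$ is bounded,
\[
e^{\ell'+\ell_*'}-e^{\ell+\ell_*}=[z]\big\{1+\bl+\bl_*+O(|[z]|+|z|+|z_*|+\ell^2+\ell_*^2)\big\}.
\]
The remainder contributes $O(\zeta^{7/4})$, as in \eqref{rem}. Removing the cutoff costs $O(\eps^2\zeta)$.
\end{proof}

We record a consequence. Suppose that, locally in $(t,x)$, $\zeta/\eps^2$ is bounded in $L^{3/2}$, $\CM/\eps^4$ is bounded in $L^1$, $\bl/\eps\rightharpoonup f$ and $z/\eps^2\rightharpoonup z_0$. Dividing \eqref{momeq} by $\eps^2$, we find
\begin{equation}\label{z0}
Lz_0=-v\cdot\na_xf,\qquad\FP z_0=0 .
\end{equation}

The thermal unknown is the renormalized entropy density
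\[
\sigma=\int\big\{\psi(F^<-M)-Mh(e^\ell)\big\}dv,\qquad s^\eps=\eps^{-2}\sigma .
\]
Since $h(e^\ell)=\frac12\ell^2+\frac13\ell^3+O(\ell^4)$, it follows from \eqref{rem} that
\begin{equation}\label{sig}
\sigma=\tfrac32c-a+\tfrac12\av{(\psi-1)\bl^2}+O(n\zeta+\zeta^{7/4}).
\end{equation}

\begin{lemma}\label{master}
Let $\Psi=\hat B-\ka_1v$. Then
\begin{multline}\label{ME}
\pa_t\big(s^\eps-\eps^{-1}\dv Z_\Psi\big)+\dv(\eps^{-1}b\,s^\eps)-\ka_1\Delta s^\eps\\
=\eps^{-4}\big(D+O(\CM)\big)-\eps^{-3}\dv\big(J_1+O(\mathcal R)\big)+\eps^{-2}\na^2:Y_1,
\end{multline}
where
\begin{align*}
J_1&=T_{\hat B}(\bl,z)+\av{(B-v)\bl z}+O\big(n^2(|a|+|c|)\big),\\
Y_1&=\av{v\otimes\Psi\,(z+\tfrac12\bl^2)}-\tfrac12\ka_1\av{(\psi-1)\bl^2}I+O(\zeta^{3/2}+\eps^2n).
\end{align*}
In particular $|J_1|\ls\zeta^{3/2}$ and $|Y_1|\ls\zeta+\eps^2n$.
\end{lemma}
\begin{proof}
The derivative of $Mh(e^\ell)$ with respect to $F$ is bounded. It equals $\log G$ at good velocities and vanishes when $|\log G|\ge2$. Symmetrize over the collisions that are not bad, and use \eqref{def} for the term $\psi F^<$. This gives
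\begin{equation}\label{sb}
\eps^2\pa_t\sigma+\eps\dv J=D+O(\CM),\qquad J=\int v\big\{\psi(F^<-M)-Mh(e^\ell)\big\}dv .
\end{equation}
The integration in $v$ is legitimate, since $\CM\ls D+\fh$ by Lemmas \ref{relax} and \ref{defect}. By \eqref{rem},
\[
J=\av{Bz}+\tfrac12\av{(B-v)\bl^2}+\av{(B-v)\bl z}+\av{(\tfrac16B-\tfrac13v)\bl^3}+O(\zeta^{7/4}).
\]
A Gaussian integration gives $\frac12\av{(B-v)\bl^2}=b(\frac32c-a)$. Moreover, when $a=c=0$,
\[
\av{(\tfrac16B-\tfrac13v)\bl^3}=-\tfrac12|b|^2b=\tfrac12b\av{(\psi-1)\bl^2}.
\]
Comparing with \eqref{sig}, we obtain
\[
J=b\sigma+\av{Bz}+\av{(B-v)\bl z}+O\big(n^2(|a|+|c|)+\zeta^{7/4}\big).
\]
Since $L\Psi=B$ and $T_\Psi=T_{\hat B}$, Lemma \ref{mom} gives
\[
\av{Bz}=-\eps^2\pa_tZ_\Psi-\eps\dv Z_{v\otimes\Psi}+T_{\hat B}(\bl,z)+O(\mathcal R).
\]
Finally, $\av{v\otimes\Psi\,\bl}=(\ka c-\ka_1(a+c))I=\ka_1(\frac32c-a)I$. Hence $Y_1:=Z_{v\otimes\Psi}-\ka_1\sigma I$ has the stated form, by \eqref{Z} and \eqref{sig}. Insert these relations in \eqref{sb} and divide by $\eps^4$.
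\end{proof}

\subsection{Passage to the limit}

\begin{proposition}\label{limit}
Assume $(\CA_1)$ and $e_0^\eps\to e_0$ in $\mathcal D'$. Let $(u,p)$ solve the Navier-Stokes equations with $u\in L^2_tH^1_x$ and $u(0)=u_0$. Assume that, on compact subsets of $[0,T]\times\Omega$,
\begin{equation}\label{hyp}
\begin{gathered}
\bl/\eps\to u\cdot v\ \text{in }L^3,\qquad\zeta/\eps^2\ \text{is bounded in }L^{3/2},\qquad\eps^{-4}D\rightharpoonup\CV\ \text{as measures},\\
\eps^{-3}\zeta^{7/4}+\eps^{-4}\CM+\eps^{-2}\fe\to0\ \text{in }L^1 .
\end{gathered}
\end{equation}
Then for every $\varphi\in C_c^\infty([0,T)\times\Omega)$,
\begin{equation}\label{weak}
-\iint s^\eps\big(\pa_t\varphi+\eps^{-1}b\cdot\na\varphi+\ka_1\Delta\varphi\big)\to(s_0,\varphi(0))+\iint(\ka_1p\Delta\varphi+\CV\varphi).
\end{equation}
If moreover $s^\eps\to s$ and
\begin{equation}\label{press}
P^\eps:=\frac1{3\eps^2}\int|v|^2(F-M)\,dv\to p+\frac13|u|^2
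\end{equation}
in $\mathcal D'$, then \eqref{conv} holds.
\end{proposition}
\begin{proof}
By Lemma \ref{entc}, $s^\eps(0)\to s_0$ and $Z_\Psi(0)/\eps\to-\ka_1u_0$. Also $Z_\Psi/\eps\to-\ka_1u$. These fields are divergence free, so $Z_\Psi$ disappears from the limit of \eqref{ME}. So do $\CM$ and $\mathcal R$.

By \eqref{z0}, $z/\eps^2\rightharpoonup z_0=-\hat A:\na u$ in $L^{3/2}_{loc}(L^2(Mdv))$. Using \eqref{gal}, we get
\[
\eps^{-3}J_1\rightharpoonup\av{\hat B\,(u\cdot v)A:\na u}=\dv\av{v\otimes\hat B\,\tfrac12(u\cdot v)^2}.
\]
On the other hand,
\[
\eps^{-2}Y_1\rightharpoonup\av{v\otimes\hat B\,\tfrac12(u\cdot v)^2}+\av{v\otimes\Psi\,z_0}-\ka_1u\otimes u .
\]
In \eqref{ME}, the first of these three terms cancels the limit of $J_1$. By isotropy, $\na^2:\av{v\otimes\Psi z_0}$ is a multiple of $\Delta\dv u=0$. The last term produces $\ka_1\Delta p$. This proves \eqref{weak}.

The first limit in \eqref{conv} follows from Lemma \ref{entc}. If $|\phi|\ls\nu^2$ and $\FP\phi=0$, then
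\begin{equation}\label{perp}
\eps^{-2}\int\phi F\,dv=\eps^{-2}\av{\phi(z+\tfrac12\bl^2)}+\eps^{-2}O(\zeta^{3/2}+\fe)\to\av{\phi f_2}.
\end{equation}
The even elements of $\ker L$ are spanned by $\psi$ and $|v|^2$. For the first,
\[
\eps^{-2}\int\psi(F-M)\,dv=s^\eps+\eps^{-2}\av{h(e^\ell)}+O(\eps^{-2}\fe)\to s+\tfrac12|u|^2=\av{\psi f_2}.
\]
For the second, use \eqref{press} and $\frac13\av{|v|^2f_2}=p+\frac13|u|^2$.
\end{proof}

\section{\texorpdfstring{$L^4$}{L4}-theory in the plane}\label{L4}
The aim of this section is the following estimate. It needs no preparation of the data.

\begin{proposition}\label{lady}
Let $\Omega=\R^2$ and $H(F_0|M)\le C_0\eps^2$. Every renormalized solution satisfies
\begin{equation}\label{L4e}
\int_0^\infty\!\!\int_{\R^2}(n^4+\zeta^2+\Lambda+\CM)\,dx\,dt\le C\eps^4,
\end{equation}
where $C$ depends only on $C_0$. Moreover, with $\mathcal F$ the Fourier transform in $x$,
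\begin{equation}\label{H1}
\int_0^\infty\!\!\int_{\R^2}\min(|\xi|^2,\eps^{-2})\,|\mathcal F(a,b,c)|^2\,d\xi\,dt\le C\eps^2 .
\end{equation}
\end{proposition}

We use the following case of Serre's inequality \cite[Theorem 2.3]{Se}.

\begin{lemma}\label{serre}
Let $\bA\in L^1(\R^3)$ and the finite measure $\fm$ take values in the positive semidefinite $3\times3$ matrices. Then
\[
\int_{\R^3}(\det\bA)^{1/2}\le C\|\Dv(\bA+\fm)\|_{L^1}^{3/2},
\]
where $\Dv$ is the row-wise divergence.
\end{lemma}
\begin{proof}
The cited theorem covers smooth, compactly supported, positive semidefinite fields. Apply it to a cutoff of a mollification of $\bA+\fm$. Then use the monotonicity of the determinant and Fatou's lemma.
\end{proof}

\begin{proof}[The proof of Proposition \ref{lady}]
Replacing $F(t,x,v)$ by $F(\eps^2t,\eps x,v)$, we may assume that $\eps=1$. Then $\iint D\ls1$ and $\int\fh\,dx\ls1$. We work on $(0,T)\times\R^2$, with constants independent of $T$, and set
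\[
I_n=\iint n^4,\qquad I_\Lambda=\iint\Lambda,\qquad I_\CM=\iint\CM .
\]
The numbers $I_n$ and $I_\CM$ are finite because $n^4+\CM\ls D+\fh$. Lemma \ref{defect} gives
\begin{equation}\label{c1}
I_\CM\ls1+(I_n+I_\Lambda)^{1/2}.
\end{equation}

\emph{Step 1: the heavy part.} Subtract the equation for $F^<$ from \eqref{cons}. By \eqref{def},
\[
|\Dv_{t,x}(\bA+\fm_h)|\ls\CM,
\]
where $\fm_h$ consists of the entries $(\fm_{ij})_{i,j\le2}$ placed in the spatial block. Also $\int|\bA|dx\ls\int\fe\,dx\ls1$. Multiply by a cutoff in time of total variation $2$; its derivative does not meet $\fm_h$. Lemma \ref{serre} then yields
\begin{equation}\label{c2}
I_\Lambda\ls(1+I_\CM)^{3/2}.
\end{equation}

\emph{Step 2: level sets.} In the equation for $\ell$, let $r_2$ be the contribution of bad collisions and $r_1$ that of the others. Then
\begin{equation}\label{tr}
(\pa_t+v\cdot\na_x)\ell=r_1+r_2,\qquad\int r_1^2\,d\varpi\ls D,\qquad\int|r_2|\,d\varpi\ls\CM .
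\end{equation}
In this step, norms in $v$ refer to $\varpi$. For $\la=2^{-j}$, $j\ge0$, let $\alpha_\la=\min((|\ell|-\la)_+,\la)$. It solves \eqref{tr} with sources $r_i^\la$ such that $|r_i^\la|\le|r_i|\one_{\la<|\ell|\le2\la}$. For any $t_\la>0$,
\[
\alpha_\la(t,x,v)=e^{-t/t_\la}\alpha_\la(0,x-tv_h,v)+\int_0^te^{-t'/t_\la}\Big(r_1^\la+r_2^\la+\frac{\alpha_\la}{t_\la}\Big)(t-t',x-t'v_h,v)\,dt' .
\]
Integrating in $v$, we write $\int\alpha_\la d\varpi=\rho_0+\rho_1+\rho_2+\rho_3$ according to the four terms. In space-time norms,
\[
\|\rho_0\|_2^2\ls t_\la,\qquad\|\rho_1\|_2\ls t_\la\|r_1^\la\|_2,\qquad\|\rho_2\|_1\ls t_\la\|r_2^\la\|_1 .
\]

The function $\rho_3$ is bounded in $L^\infty_tL^2_x$. By Bernstein's inequality, its part with frequencies $|\xi|\le k$ is $O(k)$ in $L^\infty$. Choose $k=c_1\la$, with $c_1$ so small that this part is at most $c_0\la/5$. Since
\[
\int|1+it_\la(\xi_0+v_h\cdot\xi)|^{-2}d\varpi\ls(t_\la|\xi|)^{-1}\qquad\text{for all }\xi_0\in\R,
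\]
the remaining part of $\rho_3$ has squared $L^2$ norm $O((t_\la k)^{-1}\|\alpha_\la\|_2^2)$. Take $t_\la=N_0/k$ with $N_0\ge1$. By Chebyshev's inequality, the set $E_\la=\{(t,x):\int\alpha_\la d\varpi\ge c_0\la\}$ satisfies
\[
\la^4|E_\la|\ls N_0\la+N_0^2\|r_1^\la\|_2^2+N_0\|r_2^\la\|_1+N_0^{-1}\la^2\|\alpha_\la\|_2^2 .
\]

A point where the second alternative of Lemma \ref{alt} holds belongs to $E_\la$ for the dyadic $\la\in(c_0n/4,c_0n/2]$. Furthermore $\sum_\la\la^2\alpha_\la^2\ls\ell^4$, and $\av{\ell^4}\ls\av{\bl^4+z^2}\ls n^4+D$. Summing over $\la$, we find
\[
I_n\ls I_\Lambda+N_0^2+N_0I_\CM+N_0^{-1}I_n .
\]
Fix $N_0$ large enough to absorb the last term. With \eqref{c2} and \eqref{c1} this gives
\[
I_n+I_\Lambda\ls(1+I_\CM)^{3/2}\ls1+(I_n+I_\Lambda)^{3/4}.
\]
The exponent is less than one, so \eqref{L4e} follows without any smallness.

\emph{Step 3: regularity.} Extend $\ell$ by zero outside $(0,T)$, and take the Fourier transform in $(t,x)$, with dual variable $\eta=(\xi_0,\xi)$. The extension adds two boundary terms to \eqref{tr}. Their transforms are bounded, uniformly in $\xi_0$, by a function of $(\xi,v)$ with $L^2$ norm $O(1)$.

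Test the equation with $v^\gamma\one_{|v|\le1}$, $|\gamma|\le3$. For $\eta\ne0$ the map
\[
f\mapsto\Big(\int_{|v|\le1}v^\gamma(\xi_0+v_h\cdot\xi)f\,dv\Big)_{|\gamma|\le3}
\]
is injective on $\ker L$, since a product of nonzero polynomials is nonzero. It has a left inverse that is smooth and homogeneous of degree $-1$ in $\eta$. Thus $\bl$ is obtained from the moments of the sources by a multiplier of degree $-1$, and from those of $z$ by a bounded multiplier. Recall that $\iint|z|_2^2\ls1$.

Split $(a,b,c)$ by a smooth cutoff at $|\eta|\sim1$. The space-time gradient of the low part is bounded in $L^2$, because the moments of $r_2$ have bounded Fourier transforms. At high frequencies the multiplier of degree $-1$ has an integrable kernel, so the high part is bounded in $L^2+L^1$. It is also bounded in $L^\infty$, because $\ell$ is, and hence it is bounded in $L^2$. This proves \eqref{H1}.
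\end{proof}

\section{Modulated entropy in the periodic box}\label{mod}
Let $\Omega=\T^3$ and let $u$ be as in Theorem \ref{T2}, with a smooth pressure $p$. Put $U=\eps u$ and $w=v-U$. A tilde marks the quantities of Section \ref{pre} formed from the density $w\mapsto F(t,x,U+w)$. In this section all brackets are taken in the variable $w$. Let $z_0=-\hat A(w):\na u$, so that $\av{z_0Lz_0}=\CV$. Define
\begin{align}
\CE(t)&=H(F|M_U)+\frac12\int\tr\fm,\qquad\CE(0)=H(F_0|M_{U(0)}),\notag\\
\mathcal D&=D-\aav{\tilde q^2}+\aav{(\tilde q-\eps^2[z_0])^2}=D-2\eps^2\aav{\tilde q[z_0]}+\eps^4\CV .\label{Dm}
\end{align}
The difference $D-\aav{\tilde q^2}$ is the integral of a nonnegative function.

\begin{proposition}\label{stab}
For small $\eps$,
\[
\esssup_{0\le t\le T}\CE(t)+\eps^{-2}\int_0^T\!\!\int\mathcal D\ls\CE(0)+\eps^4 .
\]
\end{proposition}
\begin{proof}
We write $f\approx f'$ if for every $\de>0$, all sufficiently small $\eps$ and almost all $t$,
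\[
\Big|\int_0^t\!\!\int(f-f')\Big|\le\de\Big(\CE(t)+\eps^{-2}\int_0^t\!\!\int\mathcal D\Big)+C_\de\Big(\CE(0)+\eps^4+\int_0^t\CE\Big).
\]

\emph{Step 1: relaxation.} Let $y=(\FI-\FP)\tilde g-\frac12\eps^2z_0$. We claim that
\begin{equation}\label{neg}
\av{\nu^2\tilde g^2}\approx0,\qquad\eps|y|_2\approx0 .
\end{equation}
Where $\tilde n>\de_0$, both quantities are $O(\tilde\fh)$. Where $\tilde n\le\de_0$, \eqref{Lg} gives
\[
\av{yLy}=\tfrac12\aav{(\tilde q-\eps^2[z_0])[y]}+O\big(|y|_\nu\tilde n(\tilde n+\eps^2+|y|_\nu)\big).
\]
Hence $|y|_\nu\ls\sqrt{\mathcal D}+\tilde n^2+\eps^4$, which proves the second claim. Treating heavy velocities by \eqref{el} and the others by \eqref{hol}, we also get
\[
\av{\nu^2\tilde g^2}\ls\tilde\fh+\eps^4+|y|_2^{7/4}\ls\tilde\fh+\eps^4+\mathcal D^{7/8}.
\]
The first claim follows, since $\mathcal D^{7/8}\le\eps^{-1}\mathcal D+\eps^7$.

\emph{Step 2: the entropy inequality.} We have
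\begin{equation}\label{HH}
H(F|M)=H(F|M_U)+\iint(U\cdot v-\tfrac12|U|^2)F\,dv\,dx .
\end{equation}
Test the two equations in \eqref{cons} with $\frac12|U|^2$ and $U$, and use \eqref{ent} and the equation for $u$. With $j=\int wF\,dv$, we obtain
\begin{equation}\label{mi}
\CE(t)+\eps^{-2}\int_0^t\!\!\int D\le\CE(0)+C\int_0^t\CE+\int_0^t\!\!\int\Big\{\eps(\na p-\mu\Delta u)\cdot j-\na u:\!\int\! A(w)F\,dv\Big\}.
\end{equation}
Let $\varrho=\int F\,dv-1=\av{2\tilde g+\tilde g^2}$. By conservation of mass,
\[
\eps\int_0^t\!\!\int\na p\cdot j=\eps^2\Big[\int p\varrho\Big]_0^t-\eps^2\int_0^t\!\!\int(\pa_tp+u\cdot\na p)\varrho,
\]
so $\eps\na p\cdot j\approx0$. By \eqref{Lg} and \eqref{neg},
\begin{equation}\label{m1}
-\na u:\int A(w)F\,dv=\av{(2\tilde g+\tilde g^2)Lz_0}\approx\aav{\tilde q[z_0]}.
\end{equation}

\emph{Step 3: the viscous term.} Let $\CT=\eps^2\pa_t+\eps v\cdot\na_x$, and write $\chi'$ for $\chi'(\log\tilde G)$. Then
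\[
\CT\tilde\ell=\chi'\frac{Q(F,F)}F-\chi'\big\{\eps^2A(w):\na u+\eps^3w\cdot(\pa_tu+u\cdot\na u)\big\}.
\]
Test this equation with $\varphi=M(w)z_0\vartheta(w/R)$, where $\vartheta\in C_c^\infty$ equals $1$ near the origin and $R=|\log\eps|$. Below, $m$ is a fixed large number. The terms at the endpoints in time are $O(\eps^2\CE(t)^{1/2}+\eps^2\CE(0)^{1/2})$.

We have $\CT\varphi=\eps M\vartheta\,w\cdot\na_xz_0+O(\eps^2\nu^mM)$, where $\na_x$ acts only on the factor $\na u$. Replacing $\tilde\ell$ by $2\tilde g$ costs $O(\eps R^m|\tilde g|_2^2)$, and then removing $\vartheta$ costs $O(\eps^2|\tilde g|_2)$. Since $w\cdot\na_xz_0$ is odd in $w$ and $z_0$ is even,
\[
-\int\tilde\ell\,\CT\varphi\,dv\approx-2\eps\av{\tilde g\,w\cdot\na_xz_0}=2\eps\mu\Delta u\cdot\av{w\tilde g}+O(\eps|y|_2)\approx\eps\mu\Delta u\cdot j .
\]

For the collision term, note that
\[
\frac{\chi'}{\tilde G}(\tilde G'\tilde G_*'-\tilde G\tilde G_*)=\tilde q+O\big(\tilde q^2+|\tilde q|(|\tilde g|+|\tilde g_*|)\big).
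\]
Write $\tilde q=(\tilde q-\eps^2[z_0])+\eps^2[z_0]$ in the remainder. Its contribution is then
\[
O\big(R^m\mathcal D+\eps^4+(R^m\sqrt{\mathcal D}+\eps^2)|\tilde g|_\nu\big)\approx0 .
\]
Removing $\vartheta$ from the main term costs $O(\eps^2\sqrt{\mathcal D}+\eps^4)$ and leaves $-\aav{\tilde q[z_0]}$.

Finally, $|\chi'-1|\ls|\tilde g|$ and $\av{wz_0}=0$. So the last term of the equation contributes $\eps^2\CV+O(\eps^2|\tilde g|_2+\eps^4)$. Altogether,
\begin{equation}\label{m2}
-\eps\mu\Delta u\cdot j\approx\aav{\tilde q[z_0]}-\eps^2\CV .
\end{equation}

Insert \eqref{m1} and \eqref{m2} in \eqref{mi}. By \eqref{Dm}, they turn $\eps^{-2}D$ into $\eps^{-2}\mathcal D$. Choose $\de$ small and apply Gronwall's lemma.
\end{proof}

\section{Convergence to the system with viscous heating}\label{pf}

\begin{proof}[The proof of Theorem \ref{T1}]
Fix $T>0$. We pass to subsequences freely, since the limit will be unique. The family $n/\eps$ is bounded in $L^\infty_tL^2_x$. By Proposition \ref{lady} it is bounded in $L^4$, and $\zeta/\eps^2$ is bounded in $L^2$. Let $(\bar a,u,\bar c)$ and $z_0$ be weak limits of $(a,b,c)/\eps$ and $z/\eps^2$. By \eqref{H1} and \eqref{z0},
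\[
u\in L^\infty_tL^2_x\cap L^2_tH^1_x,\qquad\dv u=0,\qquad z_0=-\hat A:\na u-\hat B\cdot\na\bar c .
\]

\emph{Step 1: the velocity.} Put $u^\eps=Z_v/\eps$ and $p^\eps=Z_{|v|^2}/(3\eps)$. Then $u^\eps-b/\eps\to0$ in $L^2$, and Lemma \ref{mom} gives
\begin{align*}
\pa_tu^\eps+\eps^{-1}\na p^\eps&=-\eps^{-2}\dv Z_A+O(\eps^{-3}\mathcal R),\\
\pa_tp^\eps+\tfrac53\eps^{-1}\dv u^\eps&=-\tfrac23\eps^{-2}\dv Z_B+O(\eps^{-3}\mathcal R).
\end{align*}
Here $\eps^{-2}(Z_A,Z_B)$ is bounded in $L^2$, and $\eps^{-3}\mathcal R\to0$ in $L^{8/7}+L^2+L^1$.

Localize smoothly to frequencies $k^{-1}\ls|\xi|\ls k$. The right sides are then bounded in $L^1_tL^2_x$. The solenoidal part of the localized $u^\eps$ is compact in $L^2_{loc}$, by the Aubin-Lions lemma. Its gradient part tends to zero in $L^2_{loc}$ by dispersion, as in \cite{DG}. Indeed, for $f$ with such frequencies and $\mathcal K$ compact, Plancherel's theorem in time gives
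\[
\|e^{it|\na|/\eps}f\|_{L^2(\R\times\mathcal K)}\le C_{k,\mathcal K}\sqrt\eps\,\|f\|_2,
\]
and Duhamel's formula applies. The frequencies below $k^{-1}$ are $O(k^{-1})$ in $L^\infty$. Those above $k$ are $O(k^{-1})+o(1)$ in $L^2$, by \eqref{H1}. Therefore $b/\eps\to u$ in $L^2_{loc}([0,T]\times\R^2)$.

It now follows from \eqref{Z} that
\[
\eps^{-2}Z_A\rightharpoonup\Pi:=u\otimes u-\tfrac13|u|^2I-\mu(\na u+(\na u)^T).
\]
Since $u^\eps(0)\to u_0$, the field $u$ is a weak Navier-Stokes solution in the energy class. In the plane such a solution is unique and satisfies the energy equality. Its pressure is $p=-\Delta^{-1}\na^2:(u\otimes u)\in L^2$.

\emph{Step 2: the dissipation.} We have $D-D_b=\aav{\vartheta^\eps[z]^2}$, where $\vartheta^\eps\ge0$ is bounded and tends to $1$ locally in measure. Weak lower semicontinuity gives, for bounded continuous $\varphi\ge0$ and $t\le T$,
\[
\liminf\eps^{-4}\int_0^t\!\!\int\varphi(D-D_b)\ge\int_0^t\!\!\int\varphi\av{z_0Lz_0}\ge\int_0^t\!\!\int\varphi\CV .
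\]
For almost every $t$, Lemma \ref{entc} gives $\liminf\eps^{-2}H(F(t)|M)\ge\frac12\|u(t)\|_2^2$. By the energy equality,
\[
\tfrac12\|u(t)\|_2^2+\int_0^t\!\!\int\CV=\tfrac12\|u_0\|_2^2 .
\]
In view of \eqref{ent} and $(\CA_1)$, no loss can occur in these lower bounds. As $T$ is arbitrary, we conclude that on each strip $\eps^{-4}D\rightharpoonup\CV$, while $\eps^{-4}D_b$ and $\eps^{-2}\tr\fm$ tend to zero in total mass. Lemma \ref{entc} and dominated convergence in time give
\begin{equation}\label{str}
(a,b,c)/\eps\to(0,u,0)\ \text{in }L^2((0,T)\times\R^2),\qquad\eps^{-2}\fe\to0\ \text{in }L^1((0,T)\times\R^2).
\end{equation}
The first convergence also holds in $L^3$, by interpolation with $L^4$. Lemma \ref{defect} and \eqref{L4e} show that $\eps^{-4}\CM\to0$ in $L^1$. All the conditions \eqref{hyp} are now verified.

\emph{Step 3: the bound for $s^\eps$.} On $(0,T)\times\R^2$ let $\mathcal X=L^{3/2}+L^2$ and $\mathcal Y=L^{12/11}+L^{4/3}$. Let $\mathcal G$ be the solution operator of $\pa_t-\ka_1\Delta$ with zero data. The standard heat kernel estimates show that
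\[
\mathcal G:L^1\to L^{3/2},\qquad\mathcal G\na:\mathcal Y+L^2\to\mathcal X,\qquad\mathcal G\na^2:L^2\to L^2
\]
are bounded. The free heat flow maps $L^1+H^{-1}$ into $\mathcal X$.

Let $S$ be a smooth Fourier cutoff to $|\xi|\ls1/\eps$. We have $Z_\Psi=-\ka_1b+O(\zeta+\eps^2n)$ and $\sigma=\frac32c-a+O(\zeta)$. Hence \eqref{H1} shows that $(1-S)s^\eps$ and $d^\eps:=\eps^{-1}\dv SZ_\Psi$ are bounded in $L^2$.

Apply $S$ to \eqref{ME}, and regard the result as a heat equation for $Ss^\eps-d^\eps$, with the additional source $\ka_1\Delta d^\eps$. By $(\CA_2)$, its initial value is bounded in $L^1+H^{-1}$. The families $\eps^{-4}(D+\CM)$, $\eps^{-3}(|J_1|+\zeta^{7/4})$ and $\eps^{-2}(|Y_1|+\zeta)$ are bounded in $L^1$, $L^{4/3}$ and $L^2$, respectively. The only remaining source is the divergence of a field of size $\eps^{-13/4}\CM$, whose $L^1$ norm is $O(\eps^{3/4})$. The kernel of $\na e^{\ka_1t\Delta}S$ has $L^{3/2}_x$ norm $O((t+\eps^2)^{-5/6})$, and thus $L^{3/2}_{t,x}$ norm $O(\eps^{-1/3})$. So this source contributes $o(1)$ in $\mathcal X$.

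Consequently, for every $t\le T$,
\[
\|s^\eps\|_{\mathcal X(0,t)}\le C+C\|\eps^{-1}b\,s^\eps\|_{\mathcal Y(0,t)} .
\]
The left side is finite by \eqref{sig}, and $\|fs\|_{\mathcal Y}\le\|f\|_{L^4}\|s\|_{\mathcal X}$. Divide $(0,T)$ into intervals on which $\|b/\eps\|_{L^4}\le1/(2C)$. By Proposition \ref{lady}, their number is bounded independently of $\eps$. Induction over these intervals shows that $s^\eps$ is bounded in $\mathcal X$.

Let $s$ be a weak limit. Since $b/\eps\to u$ in $L^3$, \eqref{weak} shows that $s$ solves \eqref{heat} with datum $s_0$. The same induction, with $u$ in place of $b/\eps$, proves uniqueness in $\mathcal X$.

\emph{Step 4: the pressure.} It remains to prove \eqref{press}. By \eqref{perp}, $\Pi^\eps:=\eps^{-2}\int AF\,dv$ is the sum of a family converging weakly to $\Pi$ in $L^2$ and a family tending to zero in $L^1$. The momentum equation in \eqref{cons} therefore gives $\na P^\eps\to\na(p+\frac13|u|^2)$. So it suffices to test $P^\eps$ with $\vartheta(t)\varphi(x)$, where $\vartheta\in C_c^\infty(0,T)$ and $\varphi$ is one radial test function of integral $1$.

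Let $\varphi_\eps(x)=\eps^2\varphi(\eps x)$, and let $\Theta_\eps$ be the compactly supported radial solution of $\Delta\Theta_\eps=\varphi-\varphi_\eps$. Then
\[
\|\Theta_\eps\|_2\ls\eps^{-1},\qquad\|\Theta_\eps\|_\infty\ls|\log\eps|,\qquad\|\na^2\Theta_\eps\|_\infty\ls1,\qquad\na^2\Theta_\eps\to\na^2\Delta^{-1}\varphi\ \text{in }L^2 .
\]
With $\varrho=\int(F-M)dv$, the two equations in \eqref{cons} give $\pa_t^2\varrho=\Delta P^\eps+\na^2:(\Pi^\eps+\eps^{-2}\fm)$. Hence
\[
\iint\vartheta\varphi P^\eps=\iint\vartheta\varphi_\eps P^\eps+\iint\vartheta''\Theta_\eps\varrho-\iint\vartheta\,\na^2\Theta_\eps:(\Pi^\eps+\eps^{-2}\fm).
\]
Both $\varrho$ and $\eps^2P^\eps$ are $O(|a|+|c|+\zeta+\fe)$. By \eqref{str}, each is the sum of a term that is $o(\eps)$ in $L^2$ and a term that is $o(\eps^2)$ in $L^1$. The first two integrals on the right therefore tend to zero. The last term tends to
\[
-\iint\vartheta\,\na^2\Delta^{-1}\varphi:\Pi=\iint\vartheta\varphi\,(p+\tfrac13|u|^2).
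\]
This proves \eqref{press}, and Proposition \ref{limit} gives \eqref{conv}.
\end{proof}

\begin{proof}[The proof of Theorem \ref{T2}]
The estimate \eqref{rate} is contained in Proposition \ref{stab}. Now assume $\CE(0)=o(\eps^3)$. Then
\begin{equation}\label{small}
\esssup_t\int(\tilde n^2+\tilde\fh+\tr\fm)=o(\eps^3),\qquad\iint\mathcal D=o(\eps^5).
\end{equation}

We check \eqref{hyp}. By \eqref{HH}, condition $(\CA_1)$ holds, and all the hypotheses of Lemma \ref{entc} hold at almost every time with $w=u(t)$. Thus $\eps^{-2}\fe\to0$ in $L^1$. By \eqref{Dm}, $D=\eps^4\CV+O(\mathcal D+\eps^2\sqrt{\mathcal D})$, so $\eps^{-4}D\to\CV$ in $L^1$. Since $\ell$ is a bounded Lipschitz function of $\sqrt G$,
\begin{equation}\label{near}
|\ell-\eps u\cdot v|_2\ls\tilde n+\eps^2,\qquad n\ls\tilde n+\eps,\qquad\zeta\ls\sqrt D+\tilde n^2+\eps^2 .
\end{equation}
As $\tilde n\le1$, these bounds and \eqref{small} give the conditions on $\bl$ and $\zeta$.

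For the defect, \eqref{Dm} and the Cauchy-Schwarz inequality give
\[
D_b\ls\mathcal D+\eps^4\Big(\int_{\text{bad collisions}}MM_*\,d\Sigma\Big)^{1/2}\ls\mathcal D+\eps^4\zeta .
\]
Hence $\iint D_b=o(\eps^5)$. The pointwise form of \eqref{HH} gives $\fh\ls\tilde\fh+\eps^2$, so $\fh\one_{n>\de_0}\ls\tilde\fh$. By Lemma \ref{relax}, $\iint\tau=o(\eps^3)$. Lemma \ref{defect} now yields
\[
\iint\CM=o(\eps^5)+o(\eps^{5/2}\eps^{3/2})=o(\eps^4),
\]
which completes \eqref{hyp}.

By \eqref{sig} and \eqref{near},
\[
|(\eps^{-1}b-u)s^\eps|\ls\eps^{-3}(\tilde n+\eps^2)(\tilde n+\eps^2+\sqrt D)\to0\quad\text{in }L^1 .
\]
We may therefore replace $b/\eps$ by $u$ in \eqref{weak}. Given $f\in C_c^\infty((0,T)\times\T^3)$, take for $\varphi$ the smooth solution of
\[
-\pa_t\varphi-u\cdot\na\varphi-\ka_1\Delta\varphi=f,\qquad\varphi(T)=0 .
\]
Then \eqref{weak} says that $s^\eps$ converges in $\mathcal D'$ to the solution $s$ of \eqref{heat} with datum $s_0$.

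As before, \eqref{perp} and \eqref{cons} give $\na P^\eps\to\na(p+\frac13|u|^2)$. By conservation of the total mass,
\[
\frac32\int P^\eps dx=\eps^{-2}\iint\psi(F-M)\,dv\,dx\to\int\Big(s+\frac12|u|^2\Big)dx .
\]
Thus \eqref{press} holds when $p$ is normalized by $\int(\frac32p-s)\,dx=0$, that is, by $\int\rho\,dx=0$. Proposition \ref{limit} completes the proof.
\end{proof}

\end{document}
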